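\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\Mu}{\widetilde{\Lambda}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\NL}{NL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
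\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\baselineskip=16pt
\parskip=5pt

\title{Kappa classes of hyperk\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The tautological conjecture of Bergeron--Li predicts that kappa classes on moduli spaces of polarized hyperk\"ahler varieties are combinations of Noether--Lefschetz cycles. We prove it in the Chow ring for sixfolds of generalized Kummer type with any polarization. In every dimension, we also prove it for lattice polarized varieties of $K3^{[n]}$-type which are birational to moduli spaces of sheaves. The proof combines the Torelli theorem with wall-crossing and virtual localization over the moduli space of K3 surfaces. Along the way we show that Verlinde bundles have Noether--Lefschetz Chern characters.
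\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}
\subsection{Kappa classes}
Let
\[\pi\colon\CX\to B\]
be a smooth projective family of hyperk\"ahler varieties of dimension $2n$ over a nonsingular connected quasi-projective complex variety. Let $\Lambda$ be the N\'eron--Severi lattice of a very general fiber. We call the family \textit{complete} if the period map from the universal cover of $B$ to the period domain of $\Lambda^\perp$ is a local isomorphism. The main examples are the universal families of polarized or lattice polarized varieties with level structure.

There are two natural sources of cycles on $B$.\footnote{Chow groups have rational coefficients.} The first is Hodge theory. Given finitely many classes in $H^2$, consider a connected component of the locus in the universal cover where they are all of type $(1,1)$. Its image in $B$ is a \textit{Noether--Lefschetz subvariety}. The classes of these subvarieties, including $B$ itself, span
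\[\NL^*(B)\subset\CH^*(B)\,.\]
The second is integration along the fibers. Call $\ell\in\CH^1(\CX)$ \textit{normalized} if $\pi_*(\ell\cdot c_{2n}(T_\pi))=0$. The \textit{kappa classes} are
\[\pi_*\big(\ell_1\cdots\ell_k\cdot c_{j_1}(T_\pi)\cdots c_{j_m}(T_\pi)\big)\in\CH^*(B)\]
with all $\ell_i$ normalized.\footnote{The fibers considered here have non-zero Euler characteristic, so a divisor class has a unique normalization. Changing the $\ell_i$ by elements of $\NL^1(B)$ does not affect any statement below.}

The tautological ring of a moduli space of polarized hyperk\"ahler varieties is generated by the push-forwards of kappa classes from all Noether--Lefschetz loci. The \textit{tautological conjecture} asserts that it equals $\NL^*$. It was posed by Marian--Oprea--Pandharipande~\cite{MOP17} for K3 surfaces and by Bergeron--Li~\cite{BL19} in general. Every Noether--Lefschetz locus has a finite cover which carries a complete family. It is therefore enough to treat kappa classes of complete families.

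\begin{thm}\label{thm:1}
The kappa classes of a complete family of sixfolds of generalized Kummer type lie in $\NL^*(B)$. Hence the tautological conjecture holds in the Chow ring for this deformation type and every polarization.
\end{thm}

For $X$ of $K3^{[n]}$-type with $n\geq2$, Markman~\cite{Ma11} extends $H^2(X,\BZ)$ to a unimodular lattice $\Mu$ of rank $24$ with a Hodge structure. We write $A\subset\Mu$ for the lattice of Hodge classes of a very general fiber.

\begin{thm}\label{thm:2}
Let $\CX\to B$ be a complete family of $K3^{[n]}$-type such that $A$ contains a hyperbolic plane $U$. Then its kappa classes lie in $\NL^*(B)$. The hypothesis holds whenever $\rk\Lambda\geq13$.
\end{thm}

The hypothesis says that the very general fiber is birational to a moduli space of sheaves on a K3 surface~\cite{Ad16}. It passes to Noether--Lefschetz loci, so the whole tautological ring of such a family equals $\NL^*(B)$. We do not prove the conjecture for $K3^{[n]}$-type in general. In particular, our argument does not reach the $20$-dimensional moduli spaces, for which $\rk\Lambda=1$.

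For K3 surfaces the conjecture is a theorem of Pandharipande--Yin~\cite{PY20}, which we use. In higher dimension, Bergeron--Li studied the images of tautological classes in cohomology and proved the cohomological form of the conjecture for $K3^{[2]}$-type. Their automorphic methods do not see rational equivalence.

\subsection{Verlinde bundles}
Both results rest on a statement about sheaves. Let $\CS\to B$ be a complete family of K3 surfaces with a relatively ample class $H$. Fix a Mukai vector $v=(r,\xi,s)$, where $r>0$ and $\xi$ is a section of $\Pic_{\CS/B}$. Suppose that, on every fiber, all Gieseker semistable sheaves with vector $v$ are stable, and let
\[\rho\colon M\to B\]
be their relative moduli space. Let $\gamma$ be an integral combination of normalized line bundles on $\CS$ with $\chi(\gamma,v)=0$. If $\CE$ is the universal sheaf on the moduli stack, then
\[\Theta_\gamma=\det\RHom(\gamma,\CE)^{-1}\]
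descends to $M$. The complexes $R\rho_*\Theta_\gamma$ are the analogues for K3 surfaces of the Verlinde bundles on the moduli space of curves, see~\cite{MO14}.

\begin{thm}\label{thm:3}
Let $P$ be a polynomial in the Chern classes of $T_\rho$ and of the line bundles $\Theta_\gamma$. Then $\rho_*P\in\NL^*(B)$. In particular,
\[\ch(R\rho_*\Theta_\gamma)\in\NL^*(B)\,.\]
\end{thm}

For $r=1$ this follows from~\cite{PY20} and the recursion of Ellingsrud--G\"ottsche--Lehn~\cite{EGL01}. To lower the rank we vary the stability of pairs, as Mochizuki~\cite{Mo09} does on a fixed surface. We work in $K$-theory with non-abelian localization~\cite{TW09,HL15,HL25}, an approach to wall-crossing which is also developed in~\cite{KM25}. In a family, the determinants of the destabilizing factors range over the relative Picard scheme. This is how the Noether--Lefschetz cycles arise.

\subsection{Outline}
Section~\ref{sec:NL} collects the properties of Noether--Lefschetz cycles that we need. In Section~\ref{sec:Periods} we deduce Theorem~\ref{thm:2} from Theorem~\ref{thm:3}. The point is to identify the given family with a family of Gieseker moduli spaces over the \textit{entire} base. Theorem~\ref{thm:1} then follows by means of a construction of Floccari~\cite{Fl24}. Section~\ref{sec:Walls} proves Theorem~\ref{thm:3} and does not depend on Section~\ref{sec:Periods}.

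\section{Noether--Lefschetz loci}\label{sec:NL}
\subsection{The Picard scheme}
Let $\CX\to B$ be a complete family whose fibers are K3 surfaces, or are of $K3^{[n]}$-type or generalized Kummer type. Put
\[\BE=\pi_*\Omega^2_\pi\,,\qquad\lambda=c_1(\BE)\,.\]
A connected component $B'$ of $\Pic_{\CX/B}$ is finite and unramified over $B$. Locally it is the locus where the period is orthogonal to one integral class. By completeness, $B'$ is nonsingular and there are two possibilities:
\begin{enumerate}
\item $B'\to B$ is \'etale;
\item $B'\to B$ has codimension one and normal bundle $\BE^{-1}$.
\end{enumerate}
In both cases the family over $B'$ is again complete. A composition of such maps is called a \textit{Noether--Lefschetz morphism}. The images of these morphisms are exactly the Noether--Lefschetz subvarieties.

Pullback and push-forward along finite \'etale covers preserve $\NL^*$. We may therefore pass to such covers freely.

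\begin{lemma}\label{lem:NL}
The subspace $\NL^*(B)$ is a subring containing $\lambda$.
\end{lemma}
\begin{proof}
For $\lambda$ we use the argument of~\cite{BKPS98}. The lattice $\Lambda^\perp$ has signature $(2,m)$ with $m\leq20$, so it embeds rationally into the even unimodular lattice of signature $(2,26)$. The quasi-pullback of Borcherds' form of weight $12$ is a non-zero modular form of positive weight, and it vanishes only on hyperplanes orthogonal to rational classes. On a finite \'etale cover of $B$ it is a section of a positive power of $\BE$. Thus $\lambda\in\NL^1(B)$.

Let $B'$ be a component of $\Pic_{\CX/B}$ and let $B''\to B$ be a Noether--Lefschetz morphism. Then $B'\times_BB''$ is a union of components of the Picard scheme over $B''$. Each of them has the expected dimension or has excess bundle $\BE^{-1}$. The excess intersection formula and induction show that $\NL^*(B)$ is closed under products.
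\end{proof}

\subsection{Powers of K3 surfaces}
Let $\pi\colon\CS\to B$ be a complete family of K3 surfaces, with fiber powers $\CS^k$. Let
\[D^*(\CS^k)\subset\CH^*(\CS^k)\]
be the subring generated by $\lambda$, the diagonals, and the pullbacks from the factors of $c_2(T_\pi)$ and of normalized divisor classes. Let $R^*(\CS^k)$ be the span of the push-forwards of $D^*(\CS^k_{B'})$ over all Noether--Lefschetz morphisms $B'\to B$. By Lemma~\ref{lem:NL},
\[R^*(\CS^0)=\NL^*(B)\,.\]

\begin{lemma}\label{lem:R}
The subspaces $R^*(\CS^k)$ are subrings. They are preserved by push-forward along the projections $\CS^{k+1}\to\CS^k$.
\end{lemma}
\begin{proof}
The excess intersection argument above gives the first claim.

For the second we use the main theorem of~\cite{PY20}. It concerns the moduli space of $\Lambda$-polarized K3 surfaces and certain lifts $\CL_i$ of classes spanning $\Lambda_\BQ$ to the universal surface. It states that the push-forward of every monomial in the $\CL_i$ and $c_2(T_\pi)$ is a Noether--Lefschetz class. The normalization of $\CL_i$ is
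\[\CL_i-\tfrac1{24}\pi^*\pi_*\big(\CL_i\cdot c_2(T_\pi)\big)\,,\]
so the same holds for normalized classes. A finite \'etale cover of $B$ is \'etale over this moduli space. Hence the kappa classes of every complete family of K3 surfaces lie in $\NL^*$.

Now take a monomial in $D^*(\CS^{k+1}_{B'})$. If it contains a diagonal involving the last factor, its push-forward is in $D^*(\CS^k_{B'})$. Otherwise its push-forward is an element of $D^*(\CS^k_{B'})$ times a kappa class.
\end{proof}

\section{Periods}\label{sec:Periods}
Throughout this section we assume Theorem~\ref{thm:3}.

\subsection{The Mukai lattice}
Let $X$ be projective of $K3^{[n]}$-type, $n\geq2$. Then $H^2(X,\BZ)=v^\perp\subset\Mu$ for a primitive Hodge class $v$ with $v^2=2n-2$. Call an integral Hodge class $a\in\Mu$ a \textit{wall class} if $a\notin\BQ v$ and
\[a^2\geq-2\,,\qquad0\leq\langle a,v\rangle\leq v^2/2\,.\]
We use three known facts.
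\begin{enumerate}
\item[(a)] The hyperplanes orthogonal to wall classes cut the positive cone into chambers, and the ample cone is one of these chambers~\cite{BM14,BHT15}.
\item[(b)] Suppose that a Hodge isometry $H^2(X,\BZ)\to H^2(X',\BZ)$ extends to the rank $24$ lattices and takes an ample class to an ample class. Then it is induced by a unique isomorphism. This is the Torelli theorem together with Markman's description of parallel transport~\cite[Sec.\ 1 and 9]{Ma11}. Uniqueness holds because automorphisms act faithfully on $H^2$.
\item[(c)] Let $M$ be a moduli space of $H$-stable sheaves on a K3 surface $S$, with primitive vector $v=(r,\xi,s)$, $r>0$, $v^2\geq2$, and without strictly semistable sheaves. Then $M$ is of $K3^{[n]}$-type, and Mukai's homomorphism identifies $H^2(M,\BZ)\subset\Mu$ with $v^\perp\subset H^*(S,\BZ)$, see~\cite{Yo01,Ma11}. We fix its sign so that $(0,H,\xi\cdot H/r)$ corresponds to the semiample Donaldson class~\cite[Sec.\ 8.2]{HuL10}.
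\end{enumerate}

Let $\CX\to B$ be as in Theorem~\ref{thm:2}. After a finite \'etale cover, the monodromy acts trivially on $\Lambda$ and on the discriminant group of $H^2$. Then $\Mu$ is a variation of Hodge structure over $B$, and $A$ is a constant sublattice of signature $(2,\rk A-2)$.

A hyperbolic plane $U\subset A$ gives a decomposition $\Mu=U\oplus V$, where $V$ is a variation of Hodge structure on the K3 lattice. We write vectors in Mukai's notation and put $N=A\cap V$. The plane must be chosen to suit the ample cone; on a single surface, a similar choice is made in~\cite{MYY14}.

\begin{lemma}\label{lem:cusp}
We can choose $U$ and $H\in N_\BQ$ such that $v=(r,\xi,s)$ has $r>0$ and
\[L=(0,H,\xi\cdot H/r)\in\Lambda_\BQ\]
is ample on every fiber of $\CX$.
\end{lemma}
\begin{proof}
The relatively ample classes form a non-empty open cone in $\Lambda_\BR$. Let $\Omega$ be the set of isotropic lines in $A_\BR$ which are orthogonal to some class in this cone. It is open in the real quadric. It is non-empty, since the orthogonal complement of an ample class has signature $(1,\rk A-2)$ and $\rk A\geq3$.

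Let $w_0$ be an isotropic basis vector of some hyperbolic plane in $A$. The quadric has a rational point, so its rational points are dense. Choose $w_1\in A$ spanning a line in $\Omega$, with $\langle w_0,w_1\rangle\neq0$. Choose $a\in A\cap w_1^\perp$ with $a^2\neq0$. The Eichler transvections
\[t_k(x)=x+k\langle x,w_1\rangle a-k\langle x,a\rangle w_1-\tfrac12k^2a^2\langle x,w_1\rangle w_1\]
are isometries of $A$, and the line through $t_k(w_0)$ tends to the line through $w_1$. For large $k$, the vector $w=t_k(w_0)$ is thus an isotropic basis vector of a hyperbolic plane $U$, and it is orthogonal to a relatively ample rational class $L$.

The orthogonal complement of $v$ and $L$ in $A$ is negative definite, so $\langle v,w\rangle\neq0$. Take $(0,0,1)=\pm w$, with the sign that makes $r>0$. The equations $\langle L,w\rangle=\langle L,v\rangle=0$ give the stated form of $L$.
\end{proof}

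\begin{proof}[Proof of Theorem~\ref{thm:2}]
If $\rk\Lambda\geq13$, then $\rk A\geq14$ and the discriminant group of $A$ has at most $10$ generators. Hence $A$ contains $U$ by~\cite[Cor.\ 1.13.5]{Ni79}.

Take $U$ and $H$ from Lemma~\ref{lem:cusp} and put
\[C=\max\big\{2,\ r^2(v^2+2r^2)/4\big\}\,.\]
The hyperplanes orthogonal to the non-zero vectors of $N^\vee$ with square at least $-C$ are locally finite in the positive cone of $N_\BR$. Move $H$ slightly, keeping $L$ relatively ample, so that it avoids all of them.

Let $\eta\in V$ be an integral Hodge class at any point $b\in B$. By the Hodge index theorem, its projection to $N^\vee$ has square at least $\eta^2$. Therefore
\begin{equation}\label{eq:generic}
\eta\cdot H=0\ \text{ and }\ \eta^2\geq-C\quad\Longrightarrow\quad(0,\eta,0)\perp A\,.
\end{equation}

\noindent{\bf The surfaces.} Suppose that $\eta^2=-2$ and $\eta\cdot H=0$. By~\eqref{eq:generic}, $(0,\eta,0)$ is a wall class of $X_b$ orthogonal to $L$, contrary to (a). So $(V_b,H)$ is the period of a K3 surface with an \textit{ample} class, for every $b$. After adding a level structure, the Torelli theorem and Borel's algebraicity theorem give a projective family
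\[\CS\to B\]
with $R^2\pi_*\BZ=V$ and with $H$ relatively ample. It is complete and has the same Noether--Lefschetz subvarieties as $\CX$.

\noindent{\bf Stability.} Suppose that $S_b$ carries a strictly semistable sheaf with vector $v$. We may assume that it is polystable. Let $u=(r',\xi',s')$ be the vector of a stable summand of least rank. Then $u^2\geq-2$ and $t=r'/r\leq1/2$. Equality of the reduced Hilbert polynomials means
\[u=tv+(0,\eta/r,0)\,,\qquad\eta=r\xi'-r'\xi\,,\qquad\eta\cdot H=0\,.\]
Here $\eta\neq0$ because $v$ is primitive, and $\eta^2\geq-C$ by~\cite[Thm.\ 4.C.3]{HuL10}. Now~\eqref{eq:generic} gives
\[\langle u,v\rangle=tv^2\,,\qquad\langle u,L\rangle=0\,.\]
So $u$ is a wall class orthogonal to $L$, again contrary to (a). Hence the relative moduli space $M\to B$ of sheaves with vector $v$ is smooth and projective.

\noindent{\bf Comparison.} By (c), the variations of Hodge structure on $H^2(X_b,\BZ)$ and $H^2(M_b,\BZ)$ are identified, compatibly with the rank $24$ lattices. The class $L$ is nef on $M_b$, has positive square, and is orthogonal to no wall class. It is therefore ample on $M_b$. By (b), the identification is induced by a unique isomorphism $X_b\cong M_b$.

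The scheme of polarized isomorphisms between $\CX$ and $M$ is finite and unramified over $B$. Those inducing the given identification form an open and closed subscheme which maps bijectively, hence isomorphically, to $B$. Thus $\CX\cong M$ over $B$.

The Mukai vectors of normalized line bundles on $\CS$ span $A_\BQ$. Hence the classes $c_1(\Theta_\gamma)$ span $\Lambda_\BQ$ on the fibers. By Theorem~\ref{thm:3}, they differ from their normalizations by elements of $\NL^1(B)$. Theorem~\ref{thm:3} and Lemma~\ref{lem:NL} now give the result.
\end{proof}

\subsection{Kummer sixfolds}
Let $X$ be a sixfold of generalized Kummer type. We recall the results of~\cite{Fl24}. Among the automorphisms acting trivially on $H^2(X,\BZ)$ there are $16$ involutions which each fix a fourfold $W_i$. They generate a group $G\cong(\BZ/2)^5$. At a point lying on exactly $j$ of the $W_i$, the stabilizer is $\{\pm1\}^j$, and it acts in local coordinates by signs on the first $j$ factors of $(\BC^2)^3$. Let $\widetilde X$ be the blow-up of $\bigcup W_i$. Then $Y=\widetilde X/G$ is nonsingular and of $K3^{[3]}$-type.

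\begin{proof}[Proof of Theorem~\ref{thm:1}]
The automorphisms acting trivially on $H^2$ form a finite \'etale group scheme over $B$, see~\cite{HT13}. We may thus assume that $G$ acts on $\CX$ and that the monodromy on $\Lambda$ is trivial. The construction gives smooth projective families over $B$,
\[\CX\xleftarrow{\ f\ }\widetilde\CX\xrightarrow{\ g\ }\CY\,.\]
Let $E_i$ be the exceptional divisors of $f$ and $D_i$ their images, so that $g^*D_i=2E_i$.

On a fiber, $H^2(Y,\BQ)$ is the direct sum of $H^2(X,\BQ)$ and the span of the $16$ classes $D_i$. By the Fujiki relation, the two Beauville--Bogomolov forms on $H^2(X,\BQ)$ are proportional. Hence $\CY\to B$ is complete, has Picard rank at least $17$, and has the same Noether--Lefschetz subvarieties as $\CX$. Theorem~\ref{thm:2} applies to it.

We compare the relative tangent bundles. The symplectic form identifies the determinant of the normal bundle of $W_i$ with $\BE^{-1}$. The local product structure then gives exact sequences
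\begin{gather*}
0\to T_{\widetilde\CX/B}\to f^*T_{\CX/B}\to\textstyle\bigoplus_i\BE^{-1}\otimes\CO_{E_i}(-E_i)\to0\,,\\
0\to T_{\widetilde\CX/B}\to g^*T_{\CY/B}\to\textstyle\bigoplus_i\CO_{E_i}(2E_i)\to0\,.
\end{gather*}
Consequently
\begin{equation}\label{eq:tangent}
f^*\ch T_{\CX/B}=g^*\Big(\ch T_{\CY/B}+\sum_i\big(1-e^{-D_i/2}\big)\big(e^{-\lambda-D_i/2}-e^{D_i}\big)\Big)\,.
\end{equation}

Next we compare divisors. Lift a class of $\Lambda$ to $\CH^1(\CX)$, average over $G$, and add a suitable class from $B$. This gives a lift $\ell$ with
\[f^*\ell=g^*\ell_Y\,,\qquad\ell_Y\text{ normalized on }\CY\,.\]
Write $D_i=D_i^\circ+d_i$ with $D_i^\circ$ normalized and $d_i\in\CH^1(B)$. Take $\ell$ relatively ample. Since $f_*E_i=0$, pushing forward from $\CY$ to $B$ gives
\[0=\pi_*(D_i\cdot\ell_Y^6)=\pi_*(D_i^\circ\cdot\ell_Y^6)+d_i\int_Y\ell_Y^6\,.\]
The integral is positive, so $d_i\in\NL^1(B)$.

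By~\eqref{eq:tangent}, the push-forward from $\CX$ of a monomial in the lifts $\ell$ and the Chern classes is now a combination of kappa classes of $\CY$, with coefficients which are polynomials in $\lambda$ and the $d_i$. It lies in $\NL^*(B)$. This applies in particular to $\ell\cdot c_6(T_{\CX/B})$, so we may replace each $\ell$ by its normalization on $\CX$.
\end{proof}

\section{Wall-crossing}\label{sec:Walls}
We now prove Theorem~\ref{thm:3}. Let $\CS\to B$ be a complete family of K3 surfaces. After taking a multiple and twisting from $B$, we may assume that $H$ is a normalized line bundle. Products are taken over $B$ and functors are derived. We write $K(-)$ for the Grothendieck ring of perfect complexes tensored with $\BC$, and we extend scalars in the Chow groups accordingly. This does not affect whether a rational class lies in $R^*(\CS^k)$.

\subsection{Tautological complexes}
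Let $\CZ$ be a derived stack of finite type over $B$, with one or more universal families $\CE$ of torsion-free sheaves on $\CZ\times\CS$. For $a>0$, the Adams operation $\psi^a$ sends a perfect complex $F$ to the trace of the cyclic permutation on $F^{\otimes a}$. Let $\psi^{-a}$ be its composition with duality. Symmetric and exterior powers are polynomials in the $\psi^a$.

A \textit{monomial} on $\CZ\times\CS^l$ is a class
\[\beta\cdot\prod_j\psi^{a_j}(\CE_{i_j})\,.\]
Here $\CE_i$ is one of the universal sheaves, pulled back from the $i$-th factor, and $\beta\in K(\CS^l)$ has Chern character in $D^*(\CS^l)$. A class in $K(\CZ\times\CS^k)$ is \textit{tautological} if it is a linear combination of push-forwards of monomials along projections $\CS^l\to\CS^k$.

\begin{lemma}\label{lem:taut}
Tautological classes form a ring closed under all $\psi^a$. If each of $\CE'$ and $\CE''$ is a universal sheaf or a normalized line bundle, then $\RHom(\CE',\CE'')$ and its determinant are tautological.
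\end{lemma}
\begin{proof}
Closure under products is the K\"unneth formula. Let $p$ be a projection forgetting one factor $\CS$. We have the Adams--Riemann--Roch formula
\[\psi^a(p_*x)=p_*(\tau_a\cdot\psi^ax)\,,\]
where $\tau_a\in K(\CS)$ and $\ch\tau_a$ is a polynomial in $\lambda$ and $c_2(T_\pi)$. For $a=-1$ this is Serre duality. For $a>0$, Nori's argument~\cite{No00} applies over any $\CZ$. Indeed, $(p_*F)^{\otimes a}$ is the push-forward of $F^{\boxtimes a}$. Localization for the cyclic group acting on the variety $\CS^a$ writes the unit class as the push-forward, from the small diagonal, of the inverse Euler class $\tau_a$ of the normal bundle. Multiplying by $F^{\boxtimes a}$ gives the formula. The first claim follows.

The class of $\RHom(\CE',\CE'')$ is tautological by definition. For $m\gg0$ we have a resolution
\[0\to W_1\to W_0=p^*p_*(\CE'(mH))(-mH)\to\CE'\to0\]
by vector bundles with tautological classes. For $m'\gg0$, the complexes $p_*(W_i^\vee\otimes\CE''(m'H))$ are again vector bundles with tautological classes. Since $1-[H]$ is nilpotent on $\CS$, the class $[\CO]$ is an integral combination of such powers $[H]^{m'}$. So $\RHom(\CE',\CE'')$ is an integral combination of tautological vector bundles. Its determinant is a product of their top exterior powers and the duals of these.
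\end{proof}

Suppose that $\CZ$ is quasi-smooth and cohomologically proper over $B$. Then the projection defines
\[q_*\colon K(\CZ\times\CS^k)\to K(\CS^k)\,.\]
We say that $\CZ$ is \textit{good} if $\ch(q_*x)\in R^*(\CS^k)$ for all $k$ and all tautological $x$. By Lemma~\ref{lem:R} and Grothendieck--Riemann--Roch, it suffices to test monomials with $\beta=1$.

\subsection{Sheaves and pairs}
Let $\mathbf{Pic}$ be the derived Picard scheme of $\CS/B$, obtained by rigidifying the derived Picard stack. Its relative tangent complex is $\BE^{-1}[-1]$. For $v=(r,\xi,s)$ with $r>0$, let $\CM(v)$ be the derived stack of Gieseker semistable sheaves with vector $v$. We fix the determinant by taking the derived fiber over
\[\xi\colon B\to\mathbf{Pic}\]
of the determinant morphism of~\cite{STV15}. Scalar automorphisms are retained. The trace $\Ext^2(E,E)\to H^2(\CO)$ is surjective, so $\CM(v)$ is quasi-smooth. We allow strictly semistable sheaves.

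A \textit{pair} is a torsion-free sheaf $E$ with a non-zero section $\sigma$. Let $\delta\geq0$ be a rational polynomial of degree at most one. The pair is \textit{$\delta$-semistable} if every non-zero subsheaf $E'$ satisfies
\begin{equation}\label{eq:stability}
\frac{P_{E'}+\epsilon(E')\,\delta}{\rk E'}\leq\frac{P_E+\delta}{\rk E}\,.
\end{equation}
Here $P_E$ is the Hilbert polynomial, and $\epsilon(E')$ is $1$ if $\sigma$ factors through $E'$ and $0$ otherwise. Let $\CP_\delta(v)$ be the derived stack of $\delta$-semistable pairs, with determinant fixed in the same way.

The degree two cohomology of its tangent complex is the cokernel of
\[\Ext^2(E,E)\to H^2(E)\oplus H^2(\CO)\,.\]
This is dual to the space of $(\varphi,c)\in\Hom(E,\CO)\oplus\BC$ with $\sigma\varphi+c\cdot\mathrm{id}=0$. Since $\sigma$ is injective, that space vanishes unless $\sigma$ is an isomorphism. Thus $\CP_\delta(v)$ is quasi-smooth for $(r,\xi)\neq(1,0)$.

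The truncations of $\CM(v)$, and of $\CP_\delta(v)$ for $\delta>0$, are quotient stacks with good quotients projective over $B$, see~\cite{HuL10,He98,Mo09}. The stack $\CP_0(v)$ is proper over the rigidification of $\CM(v)$. So all these stacks are cohomologically proper over $B$.

\begin{prop}\label{prop:good}
For every complete family of K3 surfaces, the stacks $\CM(v)$ are good. So are the stacks $\CP_\delta(v)$ with $(r,\xi)\neq(1,0)$.
\end{prop}

\subsection{Localization}
We use Halpern-Leistner's virtual non-abelian localization formula~\cite{HL15,HL25}. Let $\CP$ be a quasi-smooth quotient stack of finite type over a nonsingular variety $T$. Suppose that $\CP$ has a $\Theta$-stratification with open stratum $\CP^\circ$ and centers $Z$, and that $\CP$, $\CP^\circ$ and the centers are cohomologically proper over $T$. The moving part of the tangent complex along $Z$ splits as $N_+\oplus N_-$, where $N_+$ is tangent to the stratum and $N_-$ is normal to it. Then, in $K(T)$,
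\begin{equation}\label{eq:loc}
q_*x=q_*(x|_{\CP^\circ})+\sum_Z(-1)^{\rk N_-}\sum_{j\geq0}q_*\Big(x|_Z\cdot\Sym^j(N_+^\vee\oplus N_-)\cdot\det N_-\Big)\,.
\end{equation}
Only finitely many $j$ contribute.\footnote{The formula comes from filtrations of the local cohomology complexes on $\CP$, and so holds relative to $T$. The terms with large $j$ have no part of weight zero for the central $\BG_m$ on $Z$.}

We argue by induction on $r$, for all complete families at once. There are four steps:
\begin{enumerate}
\item In rank one, reduce to Hilbert schemes of points.
\item In higher rank, describe the finitely many walls between $\delta=0$ and an empty chamber.
\item Show that the centers on each wall are good.
\item Apply~\eqref{eq:loc}, and pass from pairs to sheaves.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop:good}]
\noindent{\bf Step 1.} Let $r=1$. There is a projective, generically finite and surjective base change, with nonsingular source, after which the normalized lift of $\xi$ is the class of a line bundle $\CL$ representing $\xi$. Pullback along it is injective on Chow groups. The formulas below depend only on $c_1(\CL)$, so we may compute as if $\CL$ existed on $\CS$.

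The stack $\CM(v)$ is then the trivial $\BG_m$-gerbe over a relative Hilbert scheme $\CS^{[m]}$. Its universal sheaf is $\CI\otimes\CL$, placed in weight one, where $\CI$ is the universal ideal.

If $\CP_\delta(v)$ is non-empty and $\xi\neq0$, then $\xi\cdot H>0$. Hence $p_*(\CI\otimes\CL)$ is represented by a two-term complex $F^0\to F^1$ of vector bundles. The stack $\CP_\delta(v)$ is the derived zero locus of a section of $F^1(1)$ on $\BP(F^0)$, and its universal sheaf is $\CI\otimes\CL(1)$. By the Koszul resolution, the push-forward of $\CO(j)$ to $\CS^{[m]}$ has Chern character a polynomial in the components of $\ch(F^0-F^1)$.

The relative tangent bundle of $\CS^{[m]}$ has class $1+\BE^{-1}-\RHom(\CI,\CI)$. By Grothendieck--Riemann--Roch and Lemma~\ref{lem:R}, both cases reduce to one claim: a polynomial in the Chern classes of $\CI_1,\ldots,\CI_l$ on $\CS^{[m]}\times\CS^l$ pushes forward into $R^*(\CS^l)$.

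This follows from the recursion of~\cite{EGL01}, which is valid in Chow groups and over a base. The nested Hilbert scheme is the projectivization of the universal ideal on $\CS^{[m-1]}\times\CS$, and it maps to $\CS^{[m]}$ with degree $m$. The two universal ideals on it differ by $\CO(1)\otimes\CO_\Delta$. The powers of $c_1(\CO(1))$ push forward to polynomials in the Chern classes of the ideal. So we may replace $(m,l)$ by $(m-1,l+1)$, allowing coefficients in $D^*(\CS^{l+1})$. We end with a class in $D^*(\CS^{m+l})$, and Lemma~\ref{lem:R} applies.

\vspace{8pt}
\noindent{\bf Step 2.} Let $r\geq2$. Applying~\eqref{eq:stability} to the image of $\sigma$ shows that $\CP_\delta(v)$ is empty once the linear coefficient of $\delta$ exceeds some bound. Below this bound, the maximal slopes of the sheaves $E$ are bounded above, so these sheaves form a bounded family. By Grothendieck's lemma, so do the saturated subsheaves that can destabilize them. Hence stability changes only at finitely many values of $\delta$.

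Let $\delta$ be one of these values, or zero. Put $\delta_\pm=\delta\pm\varepsilon$ for a small constant $\varepsilon>0$; for $\delta=0$ we use only $\delta_+$. The stacks $\CP_{\delta_\pm}(v)$ are open in $\CP_\delta(v)$. A pair in the complement has a Harder--Narasimhan filtration with two steps:
\begin{align*}
\delta_+&:\qquad0\to(E',\sigma)\to(E,\sigma)\to E''\to0\,,\\
\delta_-&:\qquad0\to E''\to(E,\sigma)\to(E',\sigma)\to0\,.
\end{align*}
To see this, consider the subsheaves giving equality in~\eqref{eq:stability}. In the first case $E'$ is the smallest one containing $\sigma$. In the second case $E''$ is the largest one not containing $\sigma$. In both cases $(E',\sigma)$ is $\delta_\pm$-stable, $E''$ is semistable with reduced Hilbert polynomial $(P_E+\delta)/r$, and both ranks are less than $r$.

These filtrations define $\Theta$-stratifications of $\CP_\delta(v)$. Indeed, the filtration is unique and there are no maps from the subobject to the quotient. So the stack of filtrations of a given type embeds in $\CP_\delta(v)$. By properness of the Quot scheme, it is closed in the complement of the more unstable strata.

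A center $Z$ parametrizes the direct sums $(E',\sigma)\oplus E''$ of a given type with
\[\det E'+\det E''=\xi\quad\text{in }\mathbf{Pic}\,.\]
The complexes $N_\pm$ are built from shifts of
\[\RHom(\CE',\CE'')\,,\qquad\RHom(\CE'',\CE')\,,\qquad\RHom(\CO,\CE'')\,.\]
By Lemma~\ref{lem:taut}, if $x$ is tautological, then every class on $Z\times\CS^k$ appearing in~\eqref{eq:loc} is tautological with respect to $\CE'$ and $\CE''$.

\vspace{8pt}
\noindent{\bf Step 3.} We show that $Z$ is good. If $E'$ has rank one and trivial determinant, then $(E',\sigma)=(\CO,1)$. With no condition on the determinant, this pair has zero tangent complex. The corresponding part of $Z$ is therefore $\CM(v'')$ over $B$, with determinant $\xi$. It is good by induction.

On the rest of $Z$, consider the morphism
\[\det E''\colon Z\to\mathbf{Pic}\,.\]
It meets finitely many components. Let $\mathbf{B}'$ be one of them, with truncation $B'$. Locally, $\mathbf{B}'$ is the derived zero locus of a section of $\BE^{-1}$ on a scheme \'etale over $B$. If $B'\to B$ has codimension one, then $\mathbf{B}'=B'$. If $B'\to B$ is \'etale, there is an exact triangle
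\[\BE|_{B'}[1]\to\CO_{\mathbf{B}'}\to\CO_{B'}\,.\]
By base change, the contribution of $\mathbf{B}'$ to a push-forward from $Z$ is therefore $1$ or $1-\BE$ times the corresponding push-forward from
\[Z\times_{\mathbf{Pic}}B'=\CP_{\delta_\pm}(v')\times_{B'}\CM(v'')\,.\]
The stacks on the right belong to the complete family $\CS_{B'}\to B'$. Both have fixed determinant, and both are good by induction.

A monomial in $\CE'$ and $\CE''$ is a product $x'x''$ of monomials from the two factors. Its push-forward to $\CS^l_{B'}$ is $q_*x'\cdot q_*x''$, which has Chern character in the ring $R^*(\CS^l_{B'})$. Finally, the Todd class of $B'\to B$ is a polynomial in $\lambda$. So the push-forward to $\CS^l$ has Chern character in $R^*(\CS^l)$.

\vspace{8pt}
\noindent{\bf Step 4.} Apply~\eqref{eq:loc} to $\CP_\delta(v)\times\CS^k$ over $T=\CS^k$. By Steps 2 and 3, $\CP_\delta(v)$ is good if and only if $\CP_{\delta_+}(v)$ is good, and likewise for $\delta_-$. Descending from the empty chamber, we find that every $\CP_\delta(v)$ is good, including $\CP_0(v)$.

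Twisting by $H$ preserves semistability of sheaves and preserves tautological classes. To treat $\CM(v)$ we may thus assume that $F=p_*\CE$ is a vector bundle of positive rank. Then $\CP_0(v)$ is the complement of the zero section in $F$. The push-forward of its structure sheaf to $\CM(v)$ is the sum over $j\in\BZ$ of the push-forwards of $\CO_{\BP(F)}(j)$. The part of weight zero for the scalar automorphisms is $\CO$.

A monomial has a single weight, namely $\sum a_j$. If this is non-zero, its push-forward from $\CM(v)$ vanishes. If it is zero, its push-forwards from $\CM(v)$ and from $\CP_0(v)$ agree. Hence $\CM(v)$ is good.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
All semistable sheaves are stable, so $\CM(v)$ is smooth over $B$ and is a $\BG_m$-gerbe over $M$. Let $\mathcal{T}\subset K(M)$ be the ring of classes whose pullback to $\CM(v)$ is tautological. By Lemma~\ref{lem:taut} it contains the $\Theta_\gamma$ and
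\[T_\rho=1+\BE^{-1}-\RHom(\CE,\CE)\,.\]
It is closed under the Adams operations, so $\ch(\mathcal{T})$ is a graded subring of $\CH^*(M)_\BC$. It follows that $P\cdot\td(T_\rho)^{-1}=\ch(x)$ for some $x\in\mathcal{T}$. By Grothendieck--Riemann--Roch and Proposition~\ref{prop:good},
\[\rho_*P=\ch(\rho_*x)\in\NL^*(B)\,.\qedhere\]
\end{proof}

\end{document}
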